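# Near-linear lower bounds for essential covers and for slicing the hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every essential cover of $\{\pm1\}^n$ has at least $n^{1-o(1)}$ hyperplanes. This determines the exponent in the problem of Linial and Radhakrishnan, for which the best previous exponent was $2/3$. By a different method, we prove that $\Omega(n/\log^3 n)$ hyperplanes are needed to slice all edges of the cube. The slicing bound becomes linear when the coefficients of each hyperplane have boundedly many orders of magnitude.

## 1. Introduction

We consider hyperplanes $\{\ell_i=0\}$, $i\in[k]$, where $\ell_i(x)=\sum_{j=1}^n c_{ij}x_j-c_{i0}$ has real coefficients.

### Essential covers

The hyperplanes form an *essential cover* if they cover $\{\pm1\}^n$, no proper subfamily does, and every variable has a nonzero coefficient in some $\ell_i$.

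Linial and Radhakrishnan [LR] constructed essential covers with $\lceil n/2\rceil+1$ hyperplanes and proved the lower bound $\Omega(\sqrt n)$. Yehuda and Yehudayoff [YY1] improved this to $\Omega(n^{0.52})$, and Araujo, Balogh and Mattos [ABM] to $\Omega(n^{5/9}/\log^{4/9}n)$. The best previous bound is $\Omega(n^{2/3}/\log^{2/3}n)$, due to Sauermann and Xu [SX1]. We show that the correct exponent is $1$.

**Theorem 1.** There is an absolute constant $C$ such that, for $n\ge3$, every essential cover of $\{\pm1\}^n$ has at least
$$n\exp\big(-C\sqrt{\log n\,\log\log n}\big)$$
hyperplanes.

### Slicing

A hyperplane $\{\ell=0\}$ *slices* an edge $xy$ of the cube if $\ell(x)\ell(y)<0$. Let $S(n)$ be the least number of hyperplanes slicing all edges. It is conjectured that $S(n)=\Theta(n)$, and the best upper bound is $4n/5+O(1)$ [S+].

O'Neil [O] proved $S(n)=\Omega(\sqrt n)$ in 1971. Up to logarithmic factors, the exponent was raised to $0.51$ by Yehuda and Yehudayoff [YY2], to $2/3$ by Klein [K], to $13/19$ by Sauermann and Xu [SX3], and to $8/9$ by Xie [X]. The arXiv title of [X] announces $n^{1-o(1)}$. I have seen only the version proving the exponent $8/9$, so I do not know the error term in that announcement. We lose only a polylogarithmic factor.

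**Theorem 2.** $S(n)=\Omega(n/\log^3 n)$.

In a layered threshold circuit for parity, some first-layer gate distinguishes the endpoints of each edge. Hence the first layer has $\Omega(n/\log^3n)$ gates, whatever the depth and the weights.

The *magnitude* of a real number $c\ne0$ is $\lfloor\log_2|c|\rfloor$.

**Theorem 3.** Suppose that $k$ hyperplanes slice all edges of the cube, and that for each $i$ the nonzero numbers among $c_{i1},\dots,c_{in}$ have at most $q$ distinct magnitudes. Then $k\ge n/(16q)$.

For integer coefficients in $[-W,W]$ this gives $k\ge n/(16\log_2(2W))$. The previous bound for that case was $n/(4W)$ [SX2].

The linear lower bound in full generality remains open for both problems.

### Methods and credit

Section 2 proves Theorems 2 and 3. We build a vector-valued polynomial of low degree whose direction turns by a definite angle across sliced edges. Products of the $\ell_i$ were used in [LR, SX2]. Our geometrically spaced factors resemble those in Newman's rational approximation of $|x|$ [N], a technique applied to threshold circuits by Paturi and Saks [PS].

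Sections 3 and 4 prove Theorem 1. The main new tool is a martingale analogue of Bang's plank lemma [B], which controls all coordinates of the resulting point at once. The outer strategy, fixing heavy variables and treating rows with many magnitudes separately, comes from [YY1, SX1]. The matrix optimization in Lemma 10 and its combination with discrepancy rounding also appear in [X].

Throughout, $|\cdot|$ is the Euclidean norm, $\preceq$ is the positive semidefinite order, and $\log$ is the natural logarithm. In proving Theorems 1 and 2, we may assume that $n$ is sufficiently large and $1\le k\le n$.

## 2. Slicing the cube

### 2.1. Energy and angles

Let $Q$ be the vertex set of a face of the cube, and let $f$ map $Q$ to a Euclidean space. We say that $f$ has degree at most $d$ if its coordinates are polynomials of degree at most $d$. For a free coordinate $j$ of $Q$, put
$$\|f\|_Q^2=\sum_{x\in Q}|f(x)|^2,\qquad \mathcal E_j(f,Q)=\sum_{xy}|f(x)-f(y)|^2,$$
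where the second sum is over the edges of $Q$ in direction $j$.

**Lemma 4.** If $f$ has degree at most $d$, then $\sum_j\mathcal E_j(f,Q)\le2d\|f\|_Q^2$.

*Proof.* In the Fourier–Walsh expansion on $Q$, we have $\|f\|_Q^2=|Q|\sum_S|\hat f(S)|^2$ and $\mathcal E_j(f,Q)=2|Q|\sum_{S\ni j}|\hat f(S)|^2$. Only sets with $|S|\le d$ occur. ∎

**Lemma 5.** Let $f(x)=g(x)\otimes(u(x),\eta)$, where $g$ is vector-valued, $u$ is real-valued and $\eta>0$. Suppose that $u(x)u(y)<0$ and $\eta\le\max(|u(x)|,|u(y)|)\le2\eta$. Then
$$|f(x)-f(y)|^2\ge\tfrac14\big(|f(x)|^2+|f(y)|^2\big).$$

*Proof.* The angle between $(u(x),\eta)$ and $(u(y),\eta)$ is
$$\arctan(|u(x)|/\eta)+\arctan(|u(y)|/\eta).$$
It lies between $\pi/4$ and $2\arctan2<3\pi/4$, so its cosine has absolute value at most $1/\sqrt2$. Inner products multiply under tensor products, so $|\langle f(x),f(y)\rangle|\le|f(x)||f(y)|/\sqrt2$. The claim follows because $1-1/\sqrt2>1/4$. ∎

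*Proof of Theorem 3.* For each $i$ and each magnitude $t$ occurring among $c_{i1},\dots,c_{in}$, take the two factors $(\ell_i,2^t)$ and $(\ell_i,2^{t+1})$. Their tensor product $f$ is nowhere zero and has degree at most $2qk$.

If $\ell_i$ slices an edge $xy$ in direction $j$, then $\max(|\ell_i(x)|,|\ell_i(y)|)$ lies between $|c_{ij}|$ and $2|c_{ij}|$. Thus Lemma 5 applies to every edge. Summing over the edges and using Lemma 4 gives $n/4\le4qk$. ∎

### 2.2. Arbitrary coefficients

In general there are too many magnitudes to give each its own factor. We will pass to a face on which only $O(\log^2n)$ scales per hyperplane matter, with respect to the weight $|f|^2$.

Set
$$T=\lceil17\log n\rceil,\qquad L=\lceil41\,T\log_2n\rceil,\qquad d=2kL,$$
and define
$$\psi(u)=u^L\bigotimes_{t=1}^L\frac{(u,2^{-t})}{\sqrt2}.$$
This has degree $2L$, and for $|u|\le1$,
$$(u^4/2)^L\le|\psi(u)|^2\le u^{2L}\le1.\tag{1}$$

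Suppose that $\ell_1,\dots,\ell_k$ slice all edges. After perturbing the constant terms, we may assume that no $\ell_i$ vanishes at a vertex.

A *system* consists of a face $Q$, a set $I\subseteq[k]$, and positive multiples $u_i$ of $\ell_i$ for $i\in I$, such that $|u_i|\le1$ on $Q$. Indices outside $I$ are *missing*. Write
$$f_I=\bigotimes_{i\in I}\psi(u_i),\qquad Z_Q(I)=\|f_I\|_Q^2,$$
and similarly for subsets of $I$, with $f_\emptyset=1$. Each $f_I$ is nowhere zero and has degree at most $d$.

For $0<\tau\le1$, call the system *$\tau$-stable* if
$$\tau^{|J|}Z_Q(I\setminus J)\le Z_Q(I)\qquad\text{for all }J\subseteq I.$$

**Lemma 6.** Suppose that a $\tau$-stable system on $Q$ has $r\ge1$ missing indices. Then some face of codimension at most $48d$ in $Q$ carries a $\tau n^{-81L}$-stable system with at most $15r/16$ missing indices.

*Proof.* **Step 1: restrict.** Put $f=f_I$. Starting with $Q$, split a face $P$ into two along a free coordinate $j$ whenever $\mathcal E_j(f,P)>\frac18\|f\|_P^2$. Continue until no face can be split. Choose one of the final faces $Q'$ with probability $\|f\|_{Q'}^2/\|f\|_Q^2$.

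The expected codimension of $Q'$ in $Q$ is the sum of $\|f\|_P^2/\|f\|_Q^2$ over the faces $P$ that were split. Each edge is cut at most once, so Lemma 4 bounds this sum by $16d$. Stability also gives
$$\mathbb E\sum_{J\subseteq I}\Big(\frac\tau k\Big)^{|J|}\frac{Z_{Q'}(I\setminus J)}{Z_{Q'}(I)}
=\sum_{J\subseteq I}\Big(\frac\tau k\Big)^{|J|}\frac{Z_Q(I\setminus J)}{Z_Q(I)}
\le\Big(1+\frac1k\Big)^k<3.$$
By Markov's inequality, we can fix $Q'$ of codimension at most $48d$ for which the sum on the left is at most $9$. The system is then $\tau_1$-stable on $Q'$, where $\tau_1=\tau/(9k)$.

Write $Z=Z_{Q'}$, and let $\pi$ be the probability measure on $Q'$ proportional to $|f|^2$.

**Step 2: insert.** For each missing $i$, put $u_i=\ell_i/\max_{Q'}|\ell_i|$ and
$$G_i=\{x\in Q':|u_i(x)|\ge1/(4n)\}.$$
We claim that $\pi(G_i)\ge1/4$.

If all coefficients of free variables in $u_i$ have absolute value below $1/(4n)$, then $|u_i|\ge1/2$ throughout $Q'$, and the claim holds. Otherwise there is a free direction $j$ in which every edge has an endpoint in $G_i$. For $x\notin G_i$ and its neighbour $y$ in that direction, we have
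$$|f(x)|^2\le2|f(y)|^2+2|f(x)-f(y)|^2.$$
Since $Q'$ cannot be split, summing gives $1-\pi(G_i)\le2\pi(G_i)+\frac14$. This proves the claim.

A $\pi$-random vertex therefore lies in at least $r/4$ of the sets $G_i$ on average. With probability at least $1/8$, it lies in at least $r/8$ of them. So there is a set $A$ of missing indices with
$$|A|\ge r/8,\qquad \pi\Big(\bigcap_{i\in A}G_i\Big)\ge2^{-r}/8\ge16^{-r}.$$
Put $\theta=n^{-5L}$. By (1),
$$Z(I\cup A)\ge16^{-r}(512n^4)^{-Lr}Z(I)\ge\theta^rZ(I).\tag{2}$$

**Step 3: restore stability.** Let $\tau'=\tau n^{-81L}$, so that $\tau'\le\theta^{16}\tau_1$. Choose $J\subseteq I\cup A$ maximizing $(\tau')^{|J|}Z((I\cup A)\setminus J)$. By maximality, $I'=(I\cup A)\setminus J$ gives a $\tau'$-stable system.

Using in turn (2), comparison with $J=\emptyset$, the bound $|\psi|\le1$, and $\tau_1$-stability, we get
$$\theta^rZ(I)\le Z(I\cup A)\le(\tau')^{|J|}Z(I')\le(\tau')^{|J|}Z(I\setminus J)\le\theta^{16|J|}Z(I).$$
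Thus $|J|\le r/16$, and at most $r-r/8+r/16=15r/16$ indices are missing from $I'$. ∎

*Proof of Theorem 2.* Start with the whole cube, $I=\emptyset$ and $\tau=1$. Since $(15/16)^Tk<1$, at most $T$ applications of Lemma 6 produce an $n^{-81LT}$-stable system with $I=[k]$. Its face $Q$ has codimension at most $48dT$.

Put $f=f_{[k]}$, and let $\pi$ be the probability measure on $Q$ proportional to $|f|^2$. Stability with $J=\{i\}$ says that $\mathbb E_\pi|\psi(u_i)|^{-2}\le n^{81LT}$. By (1) and Markov's inequality,
$$\pi(|u_i|<2^{-L})\le2^{-2L^2}n^{81LT}\le n^{-LT}\le\frac1{2k}.$$
Hence the set $G$ of vertices at which $|u_i|\ge2^{-L}$ for all $i$ has $\pi(G)\ge1/2$.

Let $xy$ be an edge of $Q$ with $x\in G$. It is sliced by some $u_i$, and $\max(|u_i(x)|,|u_i(y)|)\in[2^{-L},1]$. So Lemma 5 applies to one of the factors of $\psi(u_i)$. Summing over these edges and using Lemma 4 gives $\frac18\dim Q\le2d$. Therefore
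$$n\le16d+48dT\le128\,kLT=O(k\log^3n).\qquad∎$$

## 3. A plank theorem

This section proves the geometric statement behind Theorem 1.

**Proposition 7.** There is $\varepsilon=\varepsilon(n)=\exp(-\Theta(\sqrt{\log n\log\log n}))$ with the following property. Let $(a_i)$ be at most $n$ unit vectors and let $(u_j)$ be at most $n$ vectors of norm at most $\varepsilon$, all in one Euclidean space. Suppose that
$$\sum_i a_ia_i^{\mathsf T}\preceq4\sum_ju_ju_j^{\mathsf T}+\tfrac14\mathrm{Id}.\tag{3}$$
Then, for any real numbers $\mu_i$, there are $z_j\in[-1,1]$ such that
$$\Big|\Big\langle a_i,\sum_jz_ju_j\Big\rangle-\mu_i\Big|\ge1\qquad\text{for all }i.$$

Write $\phi_i(w)=\langle a_i,w\rangle-\mu_i$. We attach to each index $i$ a vector $b_i$, its *handle*, along which we move in order to change $\phi_i$. A nonempty set $J$ of indices is an *$h$-core* if
$$\sum_{l\in J}\langle a_i,b_l\rangle^2\ge h\qquad\text{for every }i\in J.$$

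The first lemma moves to a point where the nearby hyperplanes contain no core. The second uses the absence of cores to improve their handles. Put $\nu=\lceil\log_2(4n)\rceil$.

**Lemma 8.** Let $Z$ be a set of at most $n$ indices with $\sum_{i\in Z}b_ib_i^{\mathsf T}\preceq m\,\mathrm{Id}$. Let $0<h\le m$ and $R>0$, and let $Y$ be a set of at most $2n$ vectors. For every point $v$, there is $w$ in the span of these handles such that:

1. $\{i\in Z:|\phi_i(v+w)|\le R\}$ contains no $h$-core;
2. $|\langle y,w\rangle|\le27\nu R(m/h)|y|$ for every $y\in Y$.

*Proof.* Run the following Markov chain from $v$. If the set of $i\in Z$ with $|\phi_i|\le R$ at the current point contains an $h$-core, choose one such core $J$ by a fixed rule, and add the vector
$$\frac{3R}{\sqrt h}\sum_{l\in J}g_lb_l,$$
where the $g_l$ are fresh independent standard Gaussians. If there is no such core, stop.

At each step, $\phi_i$ changes by a centred Gaussian $X$. By convexity, the conditional expectation of $|\phi_i|$ does not decrease. If $i\in J$, then $X$ has standard deviation at least $3R$, so
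$$\mathbb E|\phi_i+X|\ge\mathbb E|X|\ge2R\ge|\phi_i|+R.$$

Let $w_p$ be the displacement after $p$ steps, held constant once the chain stops. Let $T_i(p)$ count the steps among these whose core contains $i$. Put $\rho=9m/h$. For $i\in Z$ we obtain
$$R\,\mathbb ET_i(p)\le\mathbb E|\langle a_i,w_p\rangle|
\le\Big(\frac{9R^2}h\sum_l\mathbb ET_l(p)\langle a_i,b_l\rangle^2\Big)^{1/2}
\le R\Big(\rho\max_l\mathbb ET_l(p)\Big)^{1/2}.$$
Taking the maximum over $i$ and letting $p\to\infty$, we see that the total counts $T_i$ satisfy $\mathbb ET_i\le\rho$. In particular, the chain stops almost surely, and its final displacement $w$ satisfies conclusion 1.

The bound $\mathbb ET_i\le\rho$ holds from every starting point. Markov's inequality and the strong Markov property therefore give
$$\Pr(T_i\ge\nu\lceil2\rho\rceil)\le2^{-\nu}.$$
With probability at least $3/4$, all $T_i$ are thus at most $3\rho\nu$.

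For a unit vector $y$, let $V_p$ be the sum of the conditional variances of the first $p$ increments of $\langle y,w_p\rangle$. On the event just described, $V_\infty\le3\rho^2\nu R^2$. For every real $\beta$, the process $\exp(\beta\langle y,w_p\rangle-\beta^2V_p/2)$ is a martingale. Taking $\beta=\pm1/(\rho R)$ gives
$$\Pr\big(|\langle y,w\rangle|>3\rho\nu R,\ V_\infty\le3\rho^2\nu R^2\big)\le2e^{-3\nu/2}\le\frac1{8n^2}.$$
A union bound over $Y$ shows that conclusion 2 holds with positive probability. ∎

**Lemma 9.** Suppose that $Z$ contains no $h$-core and that $|b_i|\le1$ for $i\in Z$. For every $\lambda>0$, there are vectors $b_i'$ ($i\in Z$) in the span of these handles such that
$$|b_i'|\le1,\qquad\sum_{i\in Z}b_i'b_i'^{\mathsf T}\preceq\lambda\,\mathrm{Id},\qquad|\langle a_i,b_i-b_i'\rangle|\le\sqrt{h/\lambda}.$$

*Proof.* Every nonempty subset of $Z$ has an element violating the core inequality. By repeatedly placing such an element last, order $Z$ as $1,\dots,p$ so that
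$$a_i^{\mathsf T}B_ia_i<h,\qquad\text{where }B_i=\sum_{l\le i}b_lb_l^{\mathsf T}.$$
Let $G_i=(\mathrm{Id}+B_i/\lambda)^{-1}$, with $G_0=\mathrm{Id}$, and put $b_i'=G_ib_i$. These vectors have norm at most $1$ and lie in the required span.

The Sherman–Morrison formula gives
$$G_{i-1}-G_i=\frac{b_i'b_i'^{\mathsf T}}{\lambda-b_i^{\mathsf T}G_ib_i}\succeq\frac{b_i'b_i'^{\mathsf T}}\lambda.$$
The denominator is positive because $G_{i-1}^{-1}=G_i^{-1}-b_ib_i^{\mathsf T}/\lambda$ is positive definite. Summing over $i$ proves the matrix bound.

Finally, $(\mathrm{Id}-G_i)^2\preceq B_i/\lambda$, since $(x/(1+x))^2\le x$ for $x\ge0$. Hence
$$|\langle a_i,b_i-b_i'\rangle|\le|(\mathrm{Id}-G_i)a_i|\le\sqrt{h/\lambda}.\qquad∎$$

*Proof of Proposition 7.* Set
$$s=\Big\lceil\sqrt{\frac{\log n}{\log\log n}}\Big\rceil,\quad K=(32n)^{1/s},\quad D=864\nu s^4K,\quad\varepsilon=\frac1{16sD}\Big(\frac K{D+1}\Big)^s.$$
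Then $\log(1/\varepsilon)=\Theta(s^{-1}\log n+s\log\log n)$, as required.

**Initial handles.** Let $M=\sum_ju_ju_j^{\mathsf T}$. Its eigenvalues are at most $n<K^s/16$. Let $P_0$ be its spectral projection for the interval $[0,1/16)$. For $1\le t\le s$, let $P_t$ be its spectral projection for $[K^{t-1}/16,K^t/16)$, and put $\Pi_t=P_t+\dots+P_s$.

By (3), $|P_0a_i|^2\le1/2$. So we can assign each $i$ a *class* $t\in[s]$ with $|P_ta_i|^2\ge1/(2s)$. Give it the initial handle $b_i=P_ta_i$. Then $|b_i|\le1$ and $\langle a_i,b_i\rangle\ge1/(2s)$. By (3) again,
$$\sum_{i\text{ of class }t}b_ib_i^{\mathsf T}\preceq\tfrac12K^t\,\mathrm{Id}.\tag{4}$$

**The stages.** Start at $v=0$ and perform stages $t=s,s-1,\dots,1$. At the start of stage $t$, we have a set $Z_t$ consisting of all indices of class $t$ and all indices of higher class that have not been discarded. Their handles lie in the range of $\Pi_t$ and satisfy
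$$|b_i|\le1,\qquad\langle a_i,b_i\rangle\ge\frac1{2s}-\frac{s-t}{4s^2},\qquad\sum_{i\in Z_t}b_ib_i^{\mathsf T}\preceq K^t\,\mathrm{Id}.\tag{5}$$
This holds for $t=s$.

At stage $t$, apply Lemma 8 to $Z_t$ with
$$m=K^t,\qquad h=h_t=\frac{K^{t-1}}{32s^4},\qquad R=R_t=(D+1)^{t-1}.$$
Take $Y$ to consist of all the $a_i$ and all the vectors $\Pi_tM^+u_j$, where $M^+$ is the pseudoinverse. We obtain $w_t$ in the range of $\Pi_t$ such that, for all $i$ and $j$,
$$|\langle a_i,w_t\rangle|\le DR_t,\qquad|\langle M^+u_j,w_t\rangle|\le16\varepsilon K^{1-t}DR_t.\tag{6}$$
Replace $v$ by $v+w_t$, and discard every $i\in Z_t$ with $|\phi_i(v)|>R_t$. The surviving indices contain no $h_t$-core.

If $t>1$, apply Lemma 9 to the survivors with $\lambda=K^{t-1}/2$. Each inner product $\langle a_i,b_i\rangle$ drops by at most $1/(4s^2)$. Add the indices of class $t-1$ with their initial handles. By (4), this gives (5) for the next stage.

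If $t=1$, then (5) gives $\langle a_i,b_i\rangle^2\ge1/(16s^2)\ge h_1$. Every singleton is then a core, so there are no survivors.

**The final point.** Every index $i$ is discarded at some stage $t$, at which time $|\phi_i|>R_t$. By (6), the later stages change $\phi_i$ by at most $\sum_{t'<t}DR_{t'}=R_t-1$. So $|\phi_i(v)|\ge1$ at the end.

Put $z_j=\langle M^+u_j,v\rangle$. As $v$ lies in the range of $M$, we have $\sum_jz_ju_j=v$. Finally, (6) gives
$$|z_j|\le16\varepsilon D\sum_{t=1}^s\Big(\frac{D+1}K\Big)^{t-1}\le1.\qquad∎$$

## 4. Essential covers

We use two published results.

**Rounding** (Bansal, Dadush, Garg and Lovett [BDGL]). There is an absolute $c>0$ with the following property. Given vectors $u_j$ of norm at most $\varepsilon$ and numbers $z_j\in[-1,1]$, there is a distribution on sign vectors $x$ such that, for every unit vector $a$ and every $t>0$,
$$\Pr\Big(\Big|\Big\langle a,\sum_j(x_j-z_j)u_j\Big\rangle\Big|\ge t\Big)\le2e^{-ct^2/\varepsilon^2}.\tag{7}$$

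**Matrix concentration** (Tropp [T]). For symmetric $p\times p$ matrices $A_j$ and independent uniform signs $\xi_j$, the operator norm satisfies
$$\Pr\Big(\Big\|\sum_j\xi_jA_j\Big\|\ge t\Big)\le2p\exp\Big(-\frac{t^2}{2\|\sum_jA_j^2\|}\Big).\tag{8}$$

Let $\varepsilon$ be as in Proposition 7. For large $n$, it is smaller than any fixed negative power of $\log n$. Put $q=\lceil10\log n\rceil$.

Given $N\subseteq[n]$, write $c_i=(c_{ij})_{j\in N}$. Call row $i$

- *null* if $c_i=0$;
- *wide* if $c_i$ has at least $8q$ distinct magnitudes;
- *active* otherwise.

**Lemma 10.** There is an absolute $c_0>0$ such that the following holds whenever $k\le c_0\varepsilon^2n/\log^2n$. There are a nonempty set $N\subseteq[n]$, vectors $u_j\in\mathbb R^N$ for $j\in N$, and unit vectors $a_i\in\mathbb R^N$ and numbers $\eta_i>0$ for the active rows, such that
$$|u_j|\le\varepsilon,\qquad c_{ij}=\eta_i\langle a_i,u_j\rangle,\qquad\sum_{i\text{ active}}a_ia_i^{\mathsf T}\preceq\sum_{j\in N}u_ju_j^{\mathsf T}.$$

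*Proof.* For an active row, let $m_i=2^t$, where $t$ is the largest magnitude in $c_i$. Then $m_i^2\le|c_i|^2\le4nm_i^2$. For a set $I$ of active rows, define
$$V(N,I)=\min_{B\succ0}\Big\{\operatorname{tr}B+n^{-2}\operatorname{tr}B^{-1}+\sum_{i\in I}\log\frac{c_i^{\mathsf T}B^{-1}c_i}{m_i^2}\Big\},$$
where $B$ is indexed by $N$. Each logarithm is at least $-\log\operatorname{tr}B$, so the objective has compact sublevel sets and the minimum exists.

At a minimizer, put
$$\eta_i=(c_i^{\mathsf T}B^{-1}c_i)^{1/2},\qquad a_i=B^{-1/2}c_i/\eta_i,\qquad u_j=B^{1/2}e_j.$$
The first-order condition is
$$B=n^{-2}B^{-1}+\sum_{i\in I}a_ia_i^{\mathsf T}.$$
Since $\sum_ju_ju_j^{\mathsf T}=B$ and $|u_j|^2=B_{jj}$, we are done if $I$ is the set of all active rows and every $B_{jj}\le\varepsilon^2$.

The first-order condition also gives $B\succeq n^{-1}\mathrm{Id}$, and hence $\operatorname{tr}B\le1+k\le2n$. So each logarithm at the minimizer is at least $-\log(2n)$, and $V\ge-k\log(2n)$.

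Start with $N=[n]$ and $I=\emptyset$, for which $V\le2$, and insert all active rows into $I$. While a minimizer has some $B_{jj}>\varepsilon^2$, do the following: delete $j$ from $N$, remove from $I$ the rows that thereby lose their largest magnitude, and then insert all active rows not in $I$. We track the effect on $V$.

*Inserting a row* increases $V$ by at most $1+\log(4n)$. To see this, use the competitor $B'=B+c_ic_i^{\mathsf T}/|c_i|^2$. Its trace is larger by $1$, the other old terms do not increase, and $c_i^{\mathsf T}B'^{-1}c_i\le|c_i|^2$.

*Deleting $j$ and removing $p$ rows* changes $V$ by at most $-\varepsilon^2+p\log(2n)$. Here use the principal submatrix of $B$ as the competitor. Its trace is smaller by $B_{jj}$. The trace of the inverse and the remaining quadratic forms do not increase, because
$$c^{\mathsf T}B^{-1}c=\max_v\big(2\langle c,v\rangle-v^{\mathsf T}Bv\big),$$
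and deleting $j$ restricts this maximum to $v_j=0$.

An active row never becomes wide. It has fewer than $8q$ magnitudes when first inserted, and it loses one whenever it is removed. Thus each row is inserted and removed at most $8q$ times.

It follows that the number of deletions is $O(k\log^2n/\varepsilon^2)$. For small $c_0$ this is less than $n/2$, so the process stops with $N\ne\emptyset$. ∎

*Proof of Theorem 1.* Suppose that an essential cover has $k\le c_0\varepsilon^2n/\log^2n$ hyperplanes. Apply Lemma 10. We will find an uncovered vertex.

**Null rows.** Every variable occurs and $N\ne\emptyset$, so some row is not null. By minimality of the cover, some vertex avoids the hyperplanes of all null rows. Fix the coordinates outside $N$ as in that vertex. Every completion then avoids these hyperplanes.

On the resulting face, each active row has the form
$$\ell_i(x)/\eta_i=\Big\langle a_i,\sum_{j\in N}x_ju_j\Big\rangle-\mu_i$$
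for some real $\mu_i$.

**Splitting the variables.** Choose independent uniform signs $\xi_j$ for $j\in N$. Let $N'=\{j:\xi_j=1\}$ and $N''=N\setminus N'$.

Put $B=\sum_{j\in N}u_ju_j^{\mathsf T}$ and $w_j=(B+\frac14\mathrm{Id})^{-1/2}u_j$. Then $|w_j|^2\le4\varepsilon^2$ and $\sum_jw_jw_j^{\mathsf T}\preceq\mathrm{Id}$. By (8), $\|\sum_j\xi_jw_jw_j^{\mathsf T}\|\le1/2$ with probability $1-o(1)$. In that case
$$\sum_{j\in N'}u_ju_j^{\mathsf T}\succeq\tfrac12B-\tfrac14\big(B+\tfrac14\mathrm{Id}\big)=\tfrac14B-\tfrac1{16}\mathrm{Id}.$$
So (3) holds for the active rows and the vectors $(u_j)_{j\in N'}$.

Each wide row has $4q$ entries with distinct magnitudes of the same parity. By Hoeffding's inequality, at least $q$ of them lie in $N''$, except with probability $e^{-q/2}\le n^{-5}$.

Fix a partition with both properties. For each wide row $i$, let $J_i\subseteq N''$ index $q$ such entries. In decreasing order of absolute value, each of these entries is more than twice the next. Hence the $2^q$ sums $\sum_{j\in J_i}\pm c_{ij}$ are distinct.

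**Choosing the vertex.** For any $y\in\mathbb R^N$, apply Proposition 7 on $N'$ with offsets $\mu_i-\langle a_i,y\rangle$, and round the result using (7). A union bound shows that there is $x'\in\{\pm1\}^{N'}$ with
$$\Big|\Big\langle a_i,\ y+\sum_{j\in N'}x'_ju_j\Big\rangle-\mu_i\Big|\ge\frac12\qquad\text{for all active }i.\tag{9}$$
Let $\Phi(y)$ be the lexicographically first such $x'$.

Now take $x''\in\{\pm1\}^{N''}$ uniformly at random. Independently, take a centred Gaussian vector $g$ with covariance $\gamma^2\mathrm{Id}$, where $\gamma=1/\log n$. Put
$$y=\sum_{j\in N''}x''_ju_j+g,\qquad x=(\Phi(y),x'').$$
The noise $g$ is too small to harm the active rows, but large enough to hide any $q$ coordinates of $x''$ from $\Phi$.

**Active rows.** By (9), $\ell_i(x)=0$ implies $|\langle a_i,g\rangle|\ge1/2$. This has probability at most $2\exp(-\frac18\log^2n)=o(1/n)$.

**Wide rows.** Fix a wide row $i$, and put $y^0=y-\sum_{j\in J_i}x''_ju_j$. Given $y^0$ and the coordinates of $x''$ outside $J_i$, the coordinates in $J_i$ are still uniform. Their signed sums are distinct, so
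$$\Pr\big(\ell_i(\Phi(y^0),x'')=0\big)\le2^{-q}.$$
Given $x''$, the vectors $y$ and $y^0$ are Gaussian with covariance $\gamma^2\mathrm{Id}$, and their means differ by a vector $\Delta$ with $|\Delta|\le q\varepsilon\le\gamma$. The likelihood ratio between these two Gaussians has second moment $\exp(|\Delta|^2/\gamma^2)\le e$. By the Cauchy–Schwarz inequality,
$$\Pr(\ell_i(x)=0)\le\sqrt{e\,2^{-q}}=o(1/n).$$

A union bound over the at most $n$ rows shows that $x$ is uncovered with positive probability. This contradiction proves that
$$k>c_0\varepsilon^2n/\log^2n=n\exp\big(-O(\sqrt{\log n\log\log n})\big).\qquad∎$$
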